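\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}

\title{Bounded Fluctuations in the Rotor-Router Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In internal diffusion-limited aggregation, particles are released one at a time from the origin of $\Z^d$, and each walks at random until it finds a vacant site, where it settles. Lawler, Bramson and Griffeath (\cite{LBG}, 1992) proved that the cluster is asymptotically a ball. The rotor-router model, due to Propp, removes the randomness: each site sends its visitors to its neighbors in a fixed cyclic order. Let $A_n$ be the cluster of $n$ particles, and let $r$ be the radius of the ball $\B_r$ of volume $n$ centered at the origin.

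Levine (\cite{Levine}, 2004) conjectured that $A_n$ too is asymptotically a ball, and showed that in the plane it contains a disc of radius of order $n^{1/4}$. Levine and Peres (\cite{LP08}, 2008; \cite{LP09}, 2009) proved the conjecture, with an inner error $O(\log r)$ and a polynomial outer error. They later reduced the outer error to $O(\log r)$ as well (\cite{LP17}, 2017). To our knowledge this is the best bound to date. It holds for every cyclic order and every initial configuration of the rotors.

Simulations with all rotors initially aligned \cite{Kleber,FL} suggest something stronger, namely that
\begin{equation}\label{main}
\B_{r-C}\cap\Z^d\subset A_n\subset\B_{r+C}
\end{equation}
for a constant $C$ independent of $n$. Whether this is so is asked in \cite{JLS,LP17}. Bounded fluctuations have been established in special geometries, such as the layered square lattice \cite{KL} and a cylinder \cite{Priezzhev}. We prove (\ref{main}) in each of the following cases (Theorem~\ref{bounded}).
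\begin{itemize}
\item[(a)] $d=2$, the cyclic order is arbitrary, and the initial configuration is periodic (for instance, aligned).
\item[(b)] $d\ge2$, the initial rotors are aligned, and the order is \emph{antipodal}, meaning that half a turn of a rotor reverses its direction.
\end{itemize}
Case (a) contains Propp's original model and both planar models of \cite{Levine}. Some assumption on the initial rotors is necessary. In every dimension $d\geq 2$ we give configurations, constant on each of two half-spaces, for which the error has order $\log r$ (Theorem~\ref{sharp}). So the bound of Levine and Peres is optimal in the generality in which they state it. We do not settle (\ref{main}) for non-antipodal orders in dimension three and higher.

The logarithm in the known bound is a sum over dyadic scales of the imbalance of the final rotors. We show that the scales above $\sqrt r$ contribute a bounded total, and that the scales below $\sqrt r$ can be bypassed. Several of our tools come from elliptic equations: Minty's monotonicity method \cite{Minty}, the div--curl argument of Murat and Tartar \cite{Murat}, auxiliary conservation laws for planar equations as in \cite{DKMO}, and the sliding method \cite{BN}. The use of entire solutions with quadratic growth recalls the work of Pegden and Smart \cite{PS} on sandpiles.

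In section 1, we express the model through flows and prove a monotonicity inequality.

In section 2, we construct periodic solutions of the routing equation and show that they determine the local imbalance of the rotors. For antipodal orders, a reflection identifies this imbalance. In the plane, a conservation law determines its form near each rational Hessian.

In section 3, we use this to estimate the odometer with error $O(\sqrt r)$ near the boundary of the cluster.

In section 4, we slide one cluster inside another to prove (\ref{main}), and we treat the half-space examples.

In section 5, we record what remains open.

\section{Preliminaries}

Let $d\ge2$ and $D=2d$. List the directions $\pm e_1,\dots,\pm e_d$ as $\epsilon_0,\dots,\epsilon_{D-1}$, with indices taken modulo $D$. This order is antipodal if $\epsilon_{j+d}=-\epsilon_j$ for all $j$. An initial configuration is a map $\rho:\Z^d\to\Z/D\Z$. The successive departures from $x$ go in the directions $\epsilon_{\rho(x)},\epsilon_{\rho(x)+1},\dots$. The rotors are \emph{aligned} if $\rho$ is constant, and have \emph{period} $\Pi$ if $\rho$ is invariant under $\Pi\Z^d$. Constants $c,C>0$ depend only on $d$ and $\Pi$. We write $\B(x,s)$ for a Euclidean ball, $\square_s(x)$ for the cube $x+[-s,s]^d$, and $\hat x=x/|x|$.

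For lattice functions and vector fields, put
\[
\nabla_if(x)=f(x+e_i)-f(x),\qquad \dv J(x)=\sum_i\bigl(J_i(x)-J_i(x-e_i)\bigr),
\]
and $\Delta=\dv\nabla$. In the continuum these symbols have their usual meaning.

Let $N_e(x,k)$ be the number of the first $k$ departures from $x$ that go in direction $e$. Extend it to all $k\in\Z$ by $N_e(x,k+D)=N_e(x,k)+1$. It is nondecreasing in $k$, and $|N_e(x,k)-k/D|<1$. For $v:\Z^d\to\Z$ define
\begin{align*}
F_i[v](x)&=N_{-e_i}\bigl(x+e_i,v(x+e_i)\bigr)-N_{e_i}\bigl(x,v(x)\bigr),\\
b[v]&=F[v]-\nabla v/D .
\end{align*}
Thus $\dv F[v](x)$ is the net number of particles gained by $x$ when every site $y$ emits $v(y)$ particles. The field $b[v]$ satisfies $|b_i[v]|\le2$, and depends on $v$ only modulo $D$. We call $v$ a \emph{solution} on a set if $\dv F[v]=1$ there. The \emph{odometer} $u=u_n$, which counts the departures from each site during the formation of $A_n$, satisfies
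\begin{equation}\label{odometer}
\dv F[u]=1_{A_n}-n\delta_0 .
\end{equation}

We use two known results. The first is the \emph{least action principle} \cite[\S3]{FL}: if $v\ge0$ has finite support and $n\delta_0+\dv F[v]\le1$, then $v\ge u_n$. The second is \cite[Theorem 4.1]{LP17}: for every order, every $\rho$ and all large $n$,
\begin{equation}\label{LP}
\B_{r-C_0\log r}\cap\Z^d\subset A_n\subset\B_{r+C_0\log r}.
\end{equation}

\begin{lemma}\label{monotone}
Let $v,v':\Z^d\to\Z$ and $s=\lfloor(v-v')/D\rfloor$. Then everywhere
\[
\nabla s\cdot\bigl(F[v]-F[v']\bigr)\ge0 .
\]
\end{lemma}

\begin{proof}
Since $v'+Ds\le v<v'+D(s+1)$, each difference $N_e(x,v(x))-N_e(x,v'(x))$ equals $s(x)$ or $s(x)+1$. So $F_i[v]-F_i[v']$ is within $1$ of the integer $\nabla_is$, and cannot have the opposite sign.
\end{proof}

The next lemma is needed only when $\Pi>1$. Its proof follows \cite[\S4.1]{LP17}.

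\begin{lemma}\label{thick}
If $x\in A_n$ and $|x|\ge C$, then every residue class modulo $\Pi\Z^d$ contains a point of $A_n$ within distance $C$ of $x$.
\end{lemma}

\begin{proof}
If $u(y)\ge k$, then $u\ge\lfloor k/D\rfloor-1$ at the neighbors of $y$. So there is a constant $k_0$ such that $u(y)\ge k_0$ implies that all sites of $\square_\Pi(y)$ are occupied. Suppose $u<k_0$ on a cube $\square_s(x)$ that avoids the origin, with $s$ an integer, and let $n_j=\#(A_n\cap\square_j(x))$. Every particle that settles in $\square_j(x)$ enters it from an occupied site of the next layer. Hence $n_j\le k_0(n_{j+1}-n_j)$ for $j<s$. This gives $(1+1/k_0)^s\le(2s+1)^d$, which bounds $s$.
\end{proof}

\section{The imbalance of the rotors}

Throughout this section $\rho$ has period $\Pi$.

\subsection{Periodic solutions}

Let $\cH$ be the set of real symmetric $d\times d$ matrices of trace $1$. For $H\in\cH$, the polynomial $q_H(x)=\frac12x\cdot Hx$ has lattice Laplacian $1$. Suppose that $H\in\cH$ and $p\in\R^d$ are rational. Call $M$ \emph{admissible} if it is a positive multiple of $2\Pi$ and $MH$, $Mp$ are integral. A \emph{periodic solution} with Hessian $H$, slope $p$ and admissible period $M$ is a solution on $\Z^d$ of the form
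\[
v/D=q_H+p\cdot x+\chi,\qquad \chi\text{ invariant under }M\Z^d .
\]
Then $v$ is periodic modulo $D$, so $b[v]$ is periodic. We call its mean $\Phi$ the \emph{drift} of $v$, and also a drift of $H$. Since $\Delta\chi=-\dv b[v]$, the mean of $|\nabla\chi|^2$ is at most $C$.

Let $\cD_H$ be the set of pairs $(p,\Phi)$ that arise in this way. Let $\mu(H)$ be the covering radius of the lattice $\Lambda_H=\Z^d+\Pi H\Z^d$. The covering radius of a lattice, times the length of a shortest nonzero dual vector, is at most $C$ \cite{Ban}. Therefore
\begin{equation}\label{cover}
\mu(H)\le C\big/\min\{|k|:0\ne k\in\Z^d,\ \Pi Hk\in\Z^d\}.
\end{equation}
We will repeatedly use the identity
\begin{equation}\label{square}
\xi\cdot(\xi+\Psi)=|\xi+\Psi/2|^2-|\Psi|^2/4 .
\end{equation}

\begin{lemma}\label{periodic}
Let $H\in\cH$ be rational.
\begin{itemize}
\item[(i)] A periodic solution exists for each rational slope and admissible period. Its slope can be changed by any element of $\Lambda_H$ without changing its period or drift.
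\item[(ii)] If $(p,\Phi),(p',\Phi')\in\cD_H$, then
\[
(p-p')\cdot(p-p'+\Phi-\Phi')\ge0,\qquad |\Phi-\Phi'|\le2\mu(H).
\]
\item[(iii)] If the order is antipodal and $\rho$ is constant, then every drift of $H$ satisfies $|\Phi+m/2|\le\mu(H)$, where $m=\epsilon_\rho+\dots+\epsilon_{\rho+d-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Start from $v=D\lfloor q_H+p\cdot x\rfloor$. Then $\dv F[v]-1$ is the Laplacian of a periodic function, so it is an integer function of sum zero on $\Z^d/M\Z^d$. While it is positive at some point, fire that point, that is, increase $v$ by one on its residue class. This moves one unit to a neighbor. If the process never stopped, some point would fire infinitely often. Since the values stay bounded, so would its neighbors, and hence all points. But a value that is nonnegative remains so. Once every point had fired, the function would thus be zero, and no further firing would be possible. So the process stops, and it stops at a solution.

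For $a\in\Pi\Z^d$ and $k\in\Z^d$, the solution $v(x+a)+Dk\cdot x$ has slope $p+Ha+k$ and the same drift.

(ii) In Lemma~\ref{monotone}, the function $s-(p-p')\cdot x$ is periodic. The field $F[v]-F[v']$ is periodic and divergence-free, with mean $p-p'+\Phi-\Phi'$. It is orthogonal to periodic gradients, so averaging gives the first inequality. By (i) we may arrange that $|p-p'+(\Phi-\Phi')/2|\le\mu(H)$, and then (\ref{square}) gives the second.

(iii) Here $N_{-e}(k+d)=N_e(k)+N_{-e}(d)$. Hence $v^*(x)=v(-x)+d$ satisfies
\[
F_i[v^*](x)=-F_i[v](-x-e_i)-m_i .
\]
So $v^*$ is a periodic solution with Hessian $H$ and drift $-\Phi-m$. Apply (ii).
\end{proof}

\subsection{Local averages}

Fix a smooth even function $\eta\ge0$, supported in $\B_1$ and positive on the closure of $\B_{1/2}$. For $\ell\ge1$, let $\eta_\ell$ be the multiple of $\eta(\cdot/\ell)$ whose sum over $\Z^d$ is $1$. Put
\[
\av f_{y,\ell}=\sum_z\eta_\ell(z)f(y+z),
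\]
and let $\|f\|_{y,\ell}$ be the root mean square of $f$ on $\square_{4\ell}(y)$. We omit subscripts when they are clear. If $X$ is divergence-free, then for any constant $f_0$,
\begin{equation}\label{parts}
\av{\nabla f\cdot X}_{y,\ell}=-\sum_{x,i}\bigl(f(x+e_i)-f_0\bigr)X_i(x)\,\nabla_i\eta_\ell(x-y).
\end{equation}

Suppose that $v=D(q+w)$ is a solution, where $q$ is a quadratic polynomial with Hessian $H\in\cH$. Then $J=\nabla w+b[v]$ is divergence-free. Define
\begin{align}
V(y)&=\av{\nabla w\cdot J}_{y,\ell}-\av{\nabla w}_{y,\ell}\cdot\av J_{y,\ell}\nonumber\\
&=\sum_{z,z'}\eta_\ell(z)\eta_\ell(z')\,\nabla\bigl[w(\cdot+z)-w(\cdot+z')\bigr](y)\cdot J(y+z).\label{cov}
\end{align}
The second form shows that $V$ has mean zero if $w$ and $J$ are periodic. The next lemma extends Lemma~\ref{periodic}(ii) to local averages.

\begin{lemma}\label{local}
Let $v$ be such a solution on $\square_{4\ell}(y)$. Let $v'$ be a periodic solution with Hessian $H'$, slope $p$, drift $\Phi$ and period $M$. Suppose that $\theta:=M/\ell+\ell|H-H'|\le1$, and put $P=\av{\nabla(v/D-q_{H'})}$. Then
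\[
(P-p)\cdot\bigl(P-p+\av{b[v]}-\Phi\bigr)\ge-V(y)-C\theta\bigl(1+\|\nabla w\|+|P-p|\bigr).
\]
\end{lemma}

\begin{proof}
Write $v/D=q_{H'}+p\cdot x+f$ and $v'/D=q_{H'}+p\cdot x+\chi$. The fields
\[
X=\nabla f+b[v]-\Phi,\qquad X'=\nabla\chi+b[v']-\Phi
\]
are divergence-free, and $X-X'=F[v]-F[v']$. Moreover $X'$ is $M$-periodic with mean zero, and $\|X'\|\le C$. The function $s$ of Lemma~\ref{monotone} equals $f-\psi$, where $\psi=\chi+O(1)$. By the Poincar\'e inequality on the torus, $\|\psi-\psi_0\|\le CM$ for some constant $\psi_0$. Lemma~\ref{monotone} gives
\[
\av{\nabla f\cdot X}\ge\av{\nabla f\cdot X'}+\av{\nabla\psi\cdot(X-X')}.
\]

By (\ref{parts}), the last term is $O((M/\ell)(1+\|\nabla f\|))$. To the other term on the right apply (\ref{parts}) with $f_0$ the mean of $f$ on $\square_{4\ell}(y)$, so that $\|f-f_0\|\le C\ell\|\nabla f\|$. Tile the lattice by cubes of side $M$. On each, $X'$ has mean zero, so we may subtract from $(f(\cdot+e_i)-f_0)\nabla_i\eta_\ell$ its mean on that cube. The Poincar\'e inequality on these cubes bounds the term by
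\[
CM\bigl(\ell^{-1}\|\nabla f\|+\ell^{-2}\|f-f_0\|\bigr)\le C(M/\ell)\|\nabla f\|.
\]
Thus $\av{\nabla f\cdot X}\ge-C\theta(1+\|\nabla f\|)$.

Finally, $\nabla f-\nabla w$ and $X-J$ oscillate by at most $C\theta$ on $\square_{4\ell}(y)$. Hence
\[
\av{\nabla f\cdot X}=\av{\nabla f}\cdot\av X+V(y)+O\bigl(\theta(1+\|\nabla w\|)\bigr).
\]
Since $\av{\nabla f}=P-p$ and $\|\nabla f\|\le|P-p|+C(1+\|\nabla w\|)$, the lemma follows.
\end{proof}

Put $\alpha=2d^2+2$. Given $R$ and an integer $T$ with $T^\alpha\le R$, call $H\in\cH$ \emph{$T$-generic} if
\[
\dist(\Pi Hk,\Z^d)\ge T^\alpha/R\quad\text{for all }k\in\Z^d\text{ with }0<|k|\le T .
\]

\begin{prop}\label{rigid}
Let $v$ be a solution on $\square_{4R}(x_0)$. Suppose that $|v/D-q|\le CR$ there, where $q$ is a quadratic polynomial whose Hessian $H$ is $T$-generic, and $T$ exceeds a large constant. Then there are a rational $H'\in\cH$ and a drift $\Phi$ of $H'$ such that
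\[
|H'-H|\le T^\alpha/R,\qquad\mu(H')\le C/T,\qquad\bigl|\av{b[v]}_{x_0,R}-\Phi\bigr|\le CT^{-1/2}.
\]
\end{prop}

\begin{proof}
By Dirichlet's theorem, there is an integer $1\le j\le T^{2d^2}$ such that for $Q=j\lfloor RT^{-\alpha}\rfloor$ every entry of $QH$ is within $T^{-2}$ of an integer. Let $QH'$ be the nearest integer matrix. It is symmetric with trace $Q$, so $H'\in\cH$. Also
\[
|H'-H|\le CT^{-2}/Q\le CT^{\alpha-2}/R .
\]
By genericity $\Pi H'k\notin\Z^d$ for $0<|k|\le T$, so (\ref{cover}) gives $\mu(H')\le C/T$.

Take a periodic solution with Hessian $H'$, slope $0$ and period $2\Pi Q$, and let $\Phi$ be its drift. Put $\ell=TQ$. Then $\ell\le R/T$ and $\theta\le C/T$. For each lattice point $y\in\square_R(x_0)$, apply Lemma~\ref{local} with a slope $p\in\Lambda_{H'}$ lying within $\mu(H')$ of $P+(\av{b[v]}_{y,\ell}-\Phi)/2$. By (\ref{square}),
\[
\tfrac14\bigl|\av{b[v]}_{y,\ell}-\Phi\bigr|^2\le V(y)+CT^{-1}\bigl(1+\|\nabla w\|_{y,\ell}\bigr),
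\]
where $w=v/D-q$.

Now average over $y$ with the weights $\eta_R(y-x_0)$. Since $\Delta w=-\dv b[v]$ and $|w|\le CR$, Caccioppoli's inequality shows that $\nabla w$, and hence $J$, has bounded root mean square on $\square_{2R}(x_0)$. Applying (\ref{parts}) at scale $R$ to each term of (\ref{cov}) then gives $|\av V_{x_0,R}|\le C\ell/R$. So the average of the right side is at most $C/T$. The average of $\av{b[v]}_{y,\ell}$ is $\av{b[v]}_{x_0,R}+O(\ell/R)$, and Jensen's inequality completes the proof.
\end{proof}

\subsection{Drifts in the plane}

For a general order there is no reflection to determine the drift. In the plane we can instead describe how it varies. Identify $\R^2$ with $\mathbb C$. Each $H\in\cH$ acts as $x\mapsto x/2+h\bar x$ for a unique complex number $h=h(H)$. The \emph{denominator} of a rational $H$ is the least integer $Q\ge1$ with $QH$ integral. If $k\ne0$ and $\Pi Hk$ are both integral, then solving $Hk=k/2+h\bar k$ for $h$ shows that $2\Pi|k|^2H$ is integral. So by (\ref{cover}),
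\begin{equation}\label{muQ}
\mu(H)\le CQ^{-1/2}.
\end{equation}

\begin{prop}\label{plane}
Let $d=2$, and let $H_*\in\cH$ be rational with denominator $Q$. There are complex numbers $\Phi_0,\kappa$, with $|\Phi_0|\le C$ and $|\kappa|\le CQ^{-1/2}$, such that the following holds. If $H\in\cH$ is rational and $\beta=h(H)-h(H_*)\ne0$, then every drift $\Phi$ of $H$ satisfies
\[
\bigl|\Phi-\Phi_0-\kappa\,\beta/\bar\beta\bigr|\le C(Q|\beta|)^{1/6}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: a continuum equation.} The closure of $\cD_{H_*}$ has a nonempty compact fiber over each $p\in\R^2$. Let $\varphi(p)$ be the lexicographically least point of this fiber. By Lemma~\ref{periodic}, the Borel function $\varphi$ is $\Z^2$-periodic, has oscillation at most $2\mu(H_*)$, and $p\mapsto p+\varphi(p)$ is monotone. For $0<\delta<1$, let $\varphi_\delta$ be $1-\delta$ times the convolution of $\varphi$ with an even mollifier supported in $\B_\delta$. Writing a prime for the Jacobian matrix of a vector field, we have
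\[
S:=\sym(I+\varphi_\delta')\ge\delta I .
\]
Averaging Lemma~\ref{periodic}(ii) against the mollifier shows that, for $(p,\Phi_1)\in\cD_{H_*}$ and $Y\in\R^2$,
\begin{equation}\label{approxmono}
(p-Y)\cdot\bigl(p-Y+\Phi_1-\varphi_\delta(Y)\bigr)\ge-C\delta(1+|p-Y|).
\end{equation}

For any $\beta\ne0$, let $B$ be the traceless symmetric matrix $x\mapsto\beta\bar x$. On the torus $\R^2/B^{-1}\Z^2$ consider the equation
\begin{equation}\label{cell}
\Delta W+\dv\varphi_\delta(Y)=0,\qquad Y=By+\nabla W(y).
\end{equation}
The operator is Lipschitz and strongly monotone, so there is a weak solution, unique up to a constant. By difference quotients its second derivatives are square integrable. Testing with $W$ shows that the mean of $|\nabla W|^2$ is at most $C$. Let $\Psi_\delta(\beta)$ be the mean of $\varphi_\delta(Y)$.

\emph{Step 2: $B\Psi_\delta(\beta)$ is linear in $B$.} Let $X=B+\nabla^2W$ be the Jacobian of $Y$. Since $\tr B=0$, equation (\ref{cell}) says that $\tr(S(Y)X)=0$. Fix $\xi\in\R^2$. Testing (\ref{cell}) with $\xi\cdot\nabla W$ shows that $\varphi_\delta(Y)\cdot(\nabla^2W)\xi$ has mean zero. So, with $\Xi=\sym(\varphi_\delta\otimes\xi)$,
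\[
\xi\cdot B\Psi_\delta(\beta)=\text{mean of }\tr\bigl(\Xi(Y)X\bigr).
\]

For a symmetric matrix field on $\R^2/\Z^2$, put
\[
\mathcal R\Xi=\partial_2^2\Xi_{11}-2\partial_1\partial_2\Xi_{12}+\partial_1^2\Xi_{22}.
\]
The scalar operator $\psi\mapsto\mathcal R(\psi S)$ is elliptic. Its adjoint is $S_{11}\partial_2^2-2S_{12}\partial_1\partial_2+S_{22}\partial_1^2$, whose kernel consists of the constants by the maximum principle. As $\mathcal R\Xi$ has mean zero, the Fredholm alternative gives a smooth periodic $\psi$ with $\mathcal R(\Xi+\psi S)=0$. In dimension two, a symmetric matrix $Z$ with $k^\perp\cdot Zk^\perp=0$, where $k\neq0$, has the form $\sym(a\otimes k)$. Applying this to each Fourier coefficient, we obtain
\[
\Xi+\psi S=\Xi_0+\sym f'
\]
with $\Xi_0$ constant and $f$ a smooth periodic vector field. Neither depends on $B$. Consequently
\[
\tr\bigl(\Xi(Y)X\bigr)=\tr(\Xi_0X)+\dv\bigl(f(Y)\bigr),
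\]
and the mean of the right side is $\tr(\Xi_0B)$, which is linear in $B$.

In complex notation, $\beta\,\overline{\Psi_\delta(\beta)}$ is a real-linear function of $\beta$. That is,
\[
\Psi_\delta(\beta)=\Phi_\delta+\kappa_\delta\,\beta/\bar\beta
\]
for some constants $\Phi_\delta,\kappa_\delta$. Since $\varphi_\delta$ is bounded and has oscillation at most $2\mu(H_*)$, we have $|\Phi_\delta|\le C$ and $|\kappa_\delta|\le\mu(H_*)$. Let $(\Phi_0,\kappa)$ be a subsequential limit as $\delta\to0$. By (\ref{muQ}) it obeys the stated bounds.

\emph{Step 3: comparison.} Put $\tau=(Q|\beta|)^{1/3}$. We may assume that $\tau$ is less than a small constant. Let $v=D(q_H+p_0\cdot x+w)$ be a periodic solution with drift $\Phi$, and take $\ell=Q/\tau^2$ and $j=\lceil1/\tau\rceil$. For each $p\in j^{-1}\Z^2$ there is a periodic solution with Hessian $H_*$, slope $p$ and period $2\Pi Qj$. Lemma~\ref{local} applies to it, with $\theta\le C\tau$ and
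\[
P=By+p_0+\av{\nabla w}_{y,\ell}+O(\tau).
\]
Given $Y\in\R^2$, choose $p$ within $\tau$ of $(P+Y)/2$, and add the inequality of Lemma~\ref{local} to (\ref{approxmono}). Both $P-p$ and $p-Y$ equal $(P-Y)/2+O(\tau)$, so at every lattice point $y$,
\begin{multline}\label{twoscale}
\tfrac12(P-Y)\cdot\bigl(P-Y+\av{b[v]}-\varphi_\delta(Y)\bigr)\\
\ge-V(y)-C(\tau+\delta)\bigl(1+\|\nabla w\|+|P-Y|\bigr).
\end{multline}

To average this, we extend the lattice fields to the plane. Let $\tilde w$ be the piecewise bilinear interpolation of $\av w$. On the unit square centered at a lattice point $y$, let $\tilde J_i$ interpolate linearly, in the $i$-th coordinate, from $\av{J_i}_{y-e_i}$ to $\av{J_i}_y$. Then $\tilde J$ is periodic and divergence-free, with mean $\Phi$. On that square, $\nabla\tilde w$ and $\tilde J$ differ from $\av{\nabla w}_y$ and $\av J_y$ by at most
\[
C\ell^{-1}(1+\|\nabla w\|_y)\le C\tau(1+\|\nabla w\|_y).
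\]

Let $\xi=(\Phi-\Psi_\delta(\beta))/2$. Since $B$ is invertible, we can translate the solution of (\ref{cell}) so that it takes the form $Y(z)=Bz+p_0+\xi+\nabla W_1(z)$ with $W_1$ periodic. For real $z$, apply (\ref{twoscale}) with $Y=Y(z)$ at the lattice point nearest to $z$. Up to errors $O(\tau(1+\|\nabla w\|))$, the two factors on its left side are
\[
-\xi+\nabla(\tilde w-W_1)\qquad\text{and}\qquad-\xi+\tilde J-\nabla W_1-\varphi_\delta(Y).
\]
As $B$ is rational, all these fields have a common period. The second factor is divergence-free with mean $\xi$, so the product has mean $-|\xi|^2$. Both factors and $\|\nabla w\|$ have bounded mean square, and $V$ has mean zero. Averaging therefore gives $|\xi|^2\le C(\tau+\delta)$. Let $\delta\to0$ along the subsequence.
\end{proof}

\section{The odometer near the boundary}

From now on $n$ is large, $R=\sqrt r$, $u=u_n$ and $b=b[u]$. We extend $b$ to $\R^d$ by making it constant on the unit cubes centered at lattice points.

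\subsection{A potential representation}

In this subsection $\rho$ is arbitrary. Let $\Gamma$ be the radial fundamental solution of $-\Delta$ on $\R^d$, and put $\gamma=n\Gamma-\Gamma*1_{\B_r}$. Then $\gamma$ vanishes outside $\B_r$. In $\B_r\setminus\{0\}$ its Hessian is
\begin{equation}\label{hessian}
H(x)=\frac Id+\frac{r^d}{|x|^d}\Bigl(\hat x\otimes\hat x-\frac Id\Bigr)\in\cH .
\end{equation}
We use this formula to define $H(x)$ for all $x\neq0$. Integrating twice along a radius gives, for $r/2\le|x|\le r$,
\begin{equation}\label{gamma}
0\le\gamma(x)-\tfrac12(r-|x|)^2\le C(r-|x|)^3/r .
\end{equation}

Let $r_+=r+2C_0\log r$ and $\Omega=\B_{r_+}$, and let $G$ be the continuum Green function of $\Omega$. Write $t=r_+-|x|$. The explicit formula for $G$ gives the standard bounds
\begin{equation}\label{green}
|\nabla_x^j\nabla_y^kG|\le C|x-y|^{2-d-j-k},\qquad|\nabla_y^kG|\le Ct\,|x-y|^{1-d-k},
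\end{equation}
for $j\le2$ and $k=1,2$. Define
\[
\cE(x)=-\int_\Omega\nabla_yG(x,y)\cdot b(y)\,dy\quad(x\in\Omega),
\]
and put $\cE=0$ outside $\Omega$. By (\ref{green}), $\cE$ changes by $O(\log r)$ over a unit distance.

\begin{lemma}\label{represent}
At lattice points with $|x|\ge r/10$,
\[
u(x)/D=\gamma(x)+\cE(x)+O(\log^2r).
\]
\end{lemma}

\begin{proof}
The lattice fundamental solution $g$, with $\Delta g=-\delta_0$ and a suitable additive constant, satisfies $g(x)=\Gamma(x)+O(|x|^{-d})$ \cite[Theorems 4.3.1 and 4.4.4]{LL}. Since $u$ has finite support, (\ref{odometer}) gives
\[
u/D=ng-g*1_{A_n}+g*\dv b .
\]
Let $\tilde A$ be the union of the unit cubes centered in $A_n$, and set
\[
f(x)=\int\Gamma(x-y)(1_{\B_r}-1_{\tilde A})(y)\,dy-\int\nabla_y\Gamma(x-y)\cdot b(y)\,dy .
\]
Sum by parts, and replace each term of the sums by the integral over the corresponding cube. The error for the term $y$ is $O((1+|x-y|)^{-d})$, and $n(g-\Gamma)(x)=O(1)$. So $u/D=\gamma+f+O(\log r)$ at lattice points with $r/10\le|x|\le2r$.

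By (\ref{LP}), $1_{\B_r}-1_{\tilde A}$ is supported in a shell of width $O(\log r)$. It follows that $f$ changes by $O(\log^2r)$ over a unit distance. Near $\partial\Omega$ both $u$ and $\gamma$ vanish, so $f=O(\log^2r)$ on $\partial\Omega$. The function
\[
f-\cE-\int_\Omega G(\cdot,y)(1_{\B_r}-1_{\tilde A})(y)\,dy
\]
is harmonic in $\Omega$ and has the same boundary values as $f$, so it is $O(\log^2r)$. The last integral is bounded by the Green potential of a shell of width $O(\log r)$ along $\partial\Omega$. This is a radial function of size $O(\log^2r)$. Outside $\Omega$ the lemma is trivial.
\end{proof}

\begin{lemma}\label{bump}
Let $|z|=r$ and $\zeta(x)=\eta((x-z)/R)$. Then
\[
\sum_{x\in\Z^d}\zeta(x)\bigl(1_{A_n}-1_{\B_r}\bigr)(x)=\int\cE\,\Delta\zeta+O(R^{d-1}).
\]
\end{lemma}

\begin{proof}
By (\ref{odometer}), $\sum\zeta1_{A_n}=\sum(u/D)\Delta\zeta-\sum\nabla\zeta\cdot b$, and the last sum is $O(R^{d-1})$. On the support of $\zeta$, the lattice Laplacian of $\gamma$ is bounded, and equals $1_{\B_r}+O(1/r)$ at distance more than $1$ from $\partial\B_r$. Hence $\sum\gamma\Delta\zeta=\sum\zeta1_{\B_r}+O(R^{d-1})$. Apply Lemma~\ref{represent}. Its error term, and the replacement of $\sum\cE\Delta\zeta$ by an integral, cost $O(R^{d-2}\log^2r)$.
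\end{proof}

\subsection{Cancellation across scales}

Fix $x\in\Omega$ with $|x|\ge r/2$. Call $L=2^j(t+R)$ a \emph{scale} if $C_1(t+R)\le L\le r/10$, where $C_1$ is a large constant. For each scale put
\[
K=L/R,\qquad\Omega_L=\{y\in\Omega:L\le|y-x|<2L\}.
\]
Let $\bar b(y)=\sum_z\eta_R(z)b(y+z)$. By (\ref{green}), a bounded field contributes $O(t)$ to the integral defining $\cE(x)$ on each $\Omega_L$, and $O(t+R)$ on the complement of their union. Also by (\ref{green}), translating $1_{\Omega_L}\nabla_yG(x,\cdot)$ by a distance at most $R$ changes it by $O(t/K)$ in $L^1$. Therefore
\begin{equation}\label{scales}
\cE(x)=-\sum_L\int_{\Omega_L}\nabla_yG(x,y)\cdot\bar b(y)\,dy+O(t+R).
\end{equation}

\begin{lemma}\label{good}
Suppose that $\rho$ is periodic. For all $y\in\Omega_L$ outside a set of volume $CK^{-1/2}L^d$, there are a rational $H'\in\cH$ and a drift $\Phi$ of $H'$ with
\[
|H'-H(y)|\le K^{1/2}/R,\qquad\mu(H')\le CK^{-c},\qquad|\bar b(y)-\Phi|\le CK^{-c}.
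\]
\end{lemma}

\begin{proof}
Let $T=\lfloor K^{1/(2\alpha+2d)}\rfloor$, so that $T^{\alpha+d}\le K^{1/2}\le R$. Discard the points with $r-|y|<10\sqrt d\,R$, which have volume $O(L^d/K)$. Discard also the points at which $H(y)$ is not $T$-generic.

To estimate the volume of the latter, fix $0<|k|\le T$. The eigenvalues of $\hat y\otimes\hat y-I/d$ have modulus between $1/d$ and $1$. So by (\ref{hessian}), as $y$ moves along a ray from the origin within $r/4\le|y|\le r$, the vector $\Pi H(y)k$ moves along a straight segment at speed comparable to $|k|/r$. This segment comes within $T^\alpha/R$ of $O(|k|)$ lattice points. The corresponding $y$ occupy a total length $O(rT^\alpha/R)=O(RT^\alpha)$ of the ray. Integrating over the rays that meet $\Omega_L$ and summing over $k$, we get volume $O(T^{\alpha+d}RL^{d-1})=O(K^{-1/2}L^d)$.

Let $y$ be one of the remaining points, and let $y_0$ be the nearest lattice point. By (\ref{LP}), $u$ is a solution on $\square_{4R}(y_0)$. On this cube, $\gamma$ differs from its quadratic Taylor polynomial at $y$ by $O(R^3/r)=O(R)$. Split the integral defining $\cE$ at distance $10\sqrt d\,R$ from $y_0$. By (\ref{green}), the near part is $O(R)$ on the cube, and the far part has Hessian $O(1/R)$. Thus $\cE$ is within $O(R)$ of an affine function there. By Lemma~\ref{represent}, Proposition~\ref{rigid} applies with $H=H(y)$.
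\end{proof}

\begin{prop}\label{coarse}
In cases (a) and (b) of the introduction, $|\cE(x)|\le C(t+R)$ for all $x\in\Omega$ with $|x|\ge r/2$.
\end{prop}

\begin{proof}
In case (b), Lemmas~\ref{good} and~\ref{periodic}(iii) show that replacing $\bar b$ by $-m/2$ changes the term $L$ of (\ref{scales}) by $O(tK^{-c})$. These errors are summable, so
\begin{equation}\label{antipodal}
\cE(x)=\frac12\int_\Omega\nabla_yG(x,y)\cdot m\,dy+O(t+R).
\end{equation}
The integral is zero because $G$ vanishes on $\partial\Omega$.

Now consider case (a). Fix a scale and let $\sigma=L/r=K/R$. A matrix in $\cH$ has two free entries. So Dirichlet's theorem gives a rational $H_*\in\cH$, with denominator $Q$, such that
\begin{equation}\label{dirichlet}
Q\le\sigma^{-1/2},\qquad Q\,|H(x)-H_*|\le C\sigma^{1/4}.
\end{equation}
By (\ref{hessian}), $h(H(y))=r^2/(2\bar y^2)$. Put $\beta(y)=r^2/(2\bar y^2)-h(H_*)$. On $\B(x,2L)$ this function multiplies distances by a factor comparable to $1/r$, and
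\begin{equation}\label{taylor}
\beta(y)=\beta(x)+h_1\,\overline{(y-x)}+O(\sigma^2),\qquad |h_1|\asymp1/r .
\end{equation}

Discard the exceptional set of Lemma~\ref{good}. Discard also the points where $|\beta(y)|\le K^{3/4}/R$, which have area $O(K^{-1/2}L^2)$. At any other $y\in\Omega_L$, the number $\beta'=h(H')-h(H_*)$ satisfies $|\beta'-\beta(y)|\le CK^{-1/4}|\beta(y)|$. By (\ref{dirichlet}) it also satisfies $Q|\beta'|\le C\sigma^{1/4}$. Proposition~\ref{plane} yields
\[
\bar b(y)=\Phi_0+\kappa\,\beta(y)/\overline{\beta(y)}+O(K^{-c}+\sigma^c),\qquad|\kappa|\le CQ^{-1/2}.
\]

With $x^*=r_+^2/\bar x$, the formula for the Green function of a disc gives
\[
\nabla_yG(x,y)\cdot\xi=\operatorname{Re}\frac{(x^*-x)\,\xi}{2\pi(y-x)(y-x^*)},\qquad|x^*-x|\le Ct .
\]
In the term $L$ of (\ref{scales}), replace $y-x^*$ by $y-x$, and replace $\Omega_L$ by a half-annulus centered at $x$. The cost is $O(t(t/L+\sigma))$. Over a half-annulus, both
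\[
\frac1{(y-x)^2}\qquad\text{and}\qquad\frac1{(y-x)^2}\cdot\frac{\overline{y-x}}{y-x}
\]
have integral zero. In particular $\Phi_0$ contributes nothing. Put $\varrho=|\beta(x)|/\sigma$. By (\ref{taylor}), $\beta(y)/\overline{\beta(y)}$ is within $O(1/\varrho)$ of a constant. It is also within $O(\varrho+\sigma)$ of a constant multiple of $\overline{(y-x)}/(y-x)$. Hence the term $L$ of (\ref{scales}) has modulus at most
\[
Ct\,\bigl(K^{-c}+\sigma^c+t/L+Q^{-1/2}\min(\varrho,1/\varrho)\bigr).
\]

The first three terms in parentheses have bounded sum over the scales. For the fourth, note that all the scales that use one and the same matrix $H_*$ contribute $O(Q^{-1/2})$ in total, since $\beta(x)$ is then fixed and $\sigma$ is dyadic. Consider the matrices $H_*$ with $2^j\le Q<2^{j+1}$. Two distinct ones are at least $4^{-j-1}$ apart. So by (\ref{dirichlet}), at most one of them is used at the scales with $\sigma^{1/4}\le c2^{-j}$. There are only $O(j+1)$ other scales. The fourth terms therefore sum to at most $C\sum_j(j+1)2^{-j/2}<\infty$.
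\end{proof}

\section{Circularity}

\subsection{Bounded fluctuations}

In this subsection we assume (a) or (b). Lemma~\ref{represent} and Proposition~\ref{coarse} give
\begin{equation}\label{estimate}
|u_n(x)/D-\gamma(x)|\le C(r-|x|+R)\qquad(r/2\le|x|\le r).
\end{equation}
At depth $R$, this error is comparable to the effect of changing the radius by a constant. That is enough to compare two clusters all the way out to their boundaries. We write $r'$ and $r''$ for the radii corresponding to $n'$ and $n''$.

\begin{lemma}\label{slide}
There is a constant $C_2$ such that, for large $n$, if $0.8r\le r'\le r$ and $a\in\Pi\Z^d$ satisfies $|a|\le r-r'-C_2$, then $A_{n'}+a\subset A_n$.
\end{lemma}

\begin{proof}
Consider a site $x$ for which $t'=r'-|x|$ lies in $[R-1,R+1]$. By (\ref{gamma}) and (\ref{estimate}),
\[
u_{n'}(x)/D\le t'^2/2+CR .
\]
On the other hand $|x+a|\ge r/2$, and $s=r-|x+a|\ge t'+C_2$. So
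\[
u_n(x+a)/D\ge s^2/2-Cs .
\]
If $C_2$ is large, it follows that $u_{n'}(x)\le u_n(x+a)$ throughout this layer. Define
\[
v(x)=\begin{cases}u_{n'}(x),&|x|\le r'-R,\\ \min\bigl(u_{n'}(x),u_n(x+a)\bigr),&|x|>r'-R.\end{cases}
\]
Then $v\le u_{n'}$ everywhere, and $v(x)\le u_n(x+a)$ for $|x|\ge r'-R-1$.

The quantity $\dv F[v](x)$ is nondecreasing in the values of $v$ at the neighbors of $x$. So where $v(x)=u_{n'}(x)$, it is at most $\dv F[u_{n'}](x)\le1-n'\delta_0(x)$. At any other site we have $|x|>r'-R$ and $v(x)=u_n(x+a)$, and it is at most $\dv F[u_n](x+a)\le1$. By the least action principle, $v\ge u_{n'}$. Thus $u_{n'}(x)\le u_n(x+a)$ whenever $|x|\ge r'-R-1$.

Let $x\in A_{n'}$. If $|x|\ge r'-R$, some neighbor $y$ sends a particle to $x$ during the formation of $A_{n'}$. Then $y+a$ sends a particle to $x+a$ during the formation of $A_n$, so $x+a\in A_n$. If $|x|<r'-R$, then $|x+a|<r-R$, and $x+a\in A_n$ by (\ref{LP}).
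\end{proof}

\begin{theorem}\label{bounded}
Suppose that either
\begin{itemize}
\item[(a)] $d=2$, the order is arbitrary, and the initial configuration has period $\Pi$; or
\item[(b)] $d\ge2$, the order is antipodal, and the initial rotors are aligned.
\end{itemize}
There is a constant $C$, depending only on $\Pi$ in case (a) and on $d$ in case (b), such that for all $n\ge1$,
\[
\B_{r-C}\cap\Z^d\subset A_n\subset\B_{r+C},
\]
where $r$ is the radius of the ball of volume $n$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. By Proposition~\ref{coarse}, the sum in Lemma~\ref{bump} is $O(R^{d-1})$. But for $C\le s\le cR$, the lattice points in a shell of width $s$ on either side of $\partial\B_r$ have total $\zeta$-weight at least $csR^{d-1}$. This proves the following.
\begin{quote}
$(*)$ For each $z$ with $|z|=r$, the ball $\B(z,R)$ contains a site of $A_n$ of norm at least $r-C$, and a site outside $A_n$ of norm at most $r+C$.
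\end{quote}
We also use the identity $|x-y|^2=(|x|-|y|)^2+|x||y||\hat x-\hat y|^2$. It shows that if $|y|+r/20\le|x|\le2r$ and $|\hat x-\hat y|\le C/R$, then
\begin{equation}\label{angle}
|x-y|\le|x|-|y|+C .
\end{equation}

Let $C_3$ be a large constant, and let $x$ be a site with $r-C_0\log r\le|x|\le r-C_3$. Choose $n'$ with $0.8r\le r'\le0.9r$. By $(*)$ for $n'$ and Lemma~\ref{thick}, there is a site $y\in A_{n'}$, congruent to $x$ modulo $\Pi\Z^d$, with $|y|\ge r'-C$ and $|y-r'\hat x|\le R+C$. By (\ref{angle}),
\[
|x-y|\le r-r'-C_3+C .
\]
If $C_3$ is large enough, Lemma~\ref{slide} applies with $a=x-y$ and gives $x\in A_n$. Together with (\ref{LP}), this proves the inner bound.

For the outer bound, suppose that $x\in A_n$ and $|x|\ge r+C_3$. By (\ref{LP}), $|x|\le r+C_0\log r$. Choose $n''$ with $1.1r\le r''\le1.2r$. By $(*)$ for $n''$, there is a site $y\notin A_{n''}$ with $|y|\le r''+C$ and $|y-r''\hat x|\le2R$. By Lemma~\ref{thick}, there is a site $x'\in A_n$ congruent to $y$ with $|x'-x|\le C$. By (\ref{angle}),
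\[
|y-x'|\le r''-r-C_3+C .
\]
For large $C_3$, Lemma~\ref{slide} gives $y=x'+(y-x')\in A_{n''}$, a contradiction.
\end{proof}

\subsection{Logarithmic fluctuations}

Fix an antipodal order. The vector $m$ of Lemma~\ref{periodic}(iii) has coordinates $\pm1$, and changes sign when $\rho$ is increased by $d$. Let $\rho^+$ be the configuration with values in $\{0,d\}$ for which $m_1=1$ on $\{x_1<0\}$ and $m_1=-1$ on $\{x_1\ge0\}$. Thus each site sends a particle toward the dividing hyperplane before it sends one away from it. Let $\rho^-=\rho^++d$.

\begin{theorem}\label{sharp}
Let $d\ge2$. There is a constant $c>0$ such that for all large $n$ the following hold. Starting from $\rho^+$, some site of norm at least $r+c\log r$ belongs to $A_n$. Starting from $\rho^-$, some site of norm at most $r-c\log r$ does not belong to $A_n$.
\end{theorem}

\begin{proof}
Proposition~\ref{rigid} involves the rotors only in a cube of side $O(R)$. So Lemma~\ref{good} remains valid, with the drifts of the relevant constant configuration, once we also discard the points within $10\sqrt d\,R$ of $\{y_1=0\}$. These have volume $O(L^d/K)$. Hence (\ref{antipodal}) holds with $m$ replaced by a field $m(y)$ that is constant on each half-space. Let $\Sigma=\Omega\cap\{y_1=0\}$. Integrating by parts, we find that for the configuration $\rho^\pm$,
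\[
\cE(x)=\pm\Theta(x)+O(t+R),\qquad\Theta(x)=\int_\Sigma G(x,y)\,dy .
\]

Take $z=re_2$ in Lemma~\ref{bump}, and let $\tilde\zeta$ be the harmonic function in $\Omega$ that equals $\zeta$ on $\partial\Omega$. By Green's formula,
\[
\int_\Omega\Theta\,\Delta\zeta=\int_\Sigma(\tilde\zeta-\zeta)=\int_\Sigma\tilde\zeta+O(R^{d-1}).
\]
The Poisson formula gives $\tilde\zeta(y)\ge cR^{d-1}(r_+-|y|)/|y-z|^d$ for $|y-z|\ge2R$. Integrate this over the part of $\Sigma$ where $2R\le|y-z|\le r/2$ and $r_+-|y|\ge|y-z|/2$. The result is $\int_\Sigma\tilde\zeta\ge cR^{d-1}\log(r/R)$. By Lemma~\ref{bump},
\[
\pm\sum_x\zeta(x)\bigl(1_{A_n}-1_{\B_r}\bigr)(x)\ge cR^{d-1}\log r .
\]
The lattice points within distance $s\ge1$ of $\partial\B_r$ have total $\zeta$-weight at most $CsR^{d-1}$, and both assertions follow.
\end{proof}

\begin{remark}
The same argument applies at $z=-re_2$. So the cluster grown from $\rho^+$ has diameter at least $2r+c\log r$, and the discrepancy cannot be removed by moving the center of the ball.
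\end{remark}

\section{Conjectures}

For aligned rotors, the one case of (\ref{main}) left open is that of non-antipodal orders with $d\ge3$. Lemma~\ref{good} holds there, and the arguments of section 4.1 would apply given Proposition~\ref{coarse}. What is missing is a substitute for Proposition~\ref{plane}, whose proof is two-dimensional. Near a boundary point with rational normal, the drift may depend on the direction in which the Hessian approaches its limit, and we see no reason why the resulting contributions to (\ref{scales}) should cancel. We therefore suspect, without proof, that the answer is different.

\begin{conjecture}
For some $d\ge3$ and some cyclic order, the cluster grown from aligned rotors does not satisfy (\ref{main}) for any constant $C$.
\end{conjecture}

Random initial rotors should lie between the extremes of Theorems~\ref{bounded} and~\ref{sharp}. The largest patches along the boundary on which they happen to agree with $\rho^\pm$ have side of order $(\log r)^{1/d}$. Theorem~\ref{sharp} suggests that such a patch displaces the boundary by the logarithm of its side.

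\begin{conjecture}
For the clockwise order on $\Z^2$ and independent uniform initial rotors, the difference between the outradius and the inradius of $A_n$ is of order $\log\log r$, with probability tending to one.
\end{conjecture}

\end{document}
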